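\documentclass[10pt,twocolumn,twoside]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{corollary}{\bf Corollary}[section]
\newtheorem{remark}{\bf Remark}[section]
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof: }}
\newcommand{\myqed}{\hfill$\Box$\par\smallskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Pp}{\mathcal{P}_{\perp}}
\newcommand{\lmin}{\lambda_{\min}}

\begin{document}

\title{Sharp Thresholds and Basis Dependency of Nuclear Norm Matrix Completion under Random Erasures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a low rank matrix by nuclear norm minimization when its entries are erased independently at random. Existing guarantees give the worst case order of the number of entries needed, but do not locate the phase transition of a given matrix. We locate it, up to a factor $1+o(1)$, for every matrix of bounded rank whose leverage scores satisfy a moment condition. Each row and each column is viewed as a small erasure channel. We prove that exact recovery sets in at the sampling rate at which none of these channels amplifies noise any longer.

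The threshold depends on the singular bases, and we evaluate it in three cases. For an $n\times n$ matrix of any fixed rank in the random orthogonal model of Cand\`es and Recht, it is $(2+\sqrt2)\,n\log n$ entries. For flat bases such as the low frequency Fourier basis, it is $n\log n$. When the largest leverage score is much greater than $(\log n)/n$, the critical sampling probability equals that score.
\end{abstract}

\section{Introduction}

A matrix of low rank is observed through a channel that erases most of its entries. The receiver outputs the matrix of least nuclear norm that agrees with the surviving entries. We ask exactly how many entries must survive for this output to be correct.

\subsection{System Model and Formulation of the Problems}

Let $M=U\Sigma V^\T$ be a real $n_1\times n_2$ matrix of rank $r\ge1$, where $U$ and $V$ have $r$ orthonormal columns and $\Sigma$ is diagonal and positive. We take $n=n_1\le n_2$ and write $L=\log n$. Each position belongs to the observed set $\Omega$ independently with probability $p$, so the expected number of observations is $m=pn_1n_2$. The receiver solves
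\begin{equation}\label{eq:nnm}
\min_X \|X\|_*\quad\text{subject to}\quad X_{ij}=M_{ij},\ (i,j)\in\Omega .
\end{equation}
We say that \eqref{eq:nnm} \emph{succeeds} if $M$ is its unique minimizer. Success is preserved when entries are added to $\Omega$. Hence our thresholds also apply when $\Omega$ is a uniformly random set of $m$ positions.

We regard $\Omega$ as a bipartite graph whose vertices are the rows $i$ and the columns $j$, and we denote the neighborhood of a vertex $v$ by $N(v)$. Let $x_i\in\R^r$ be $\sqrt n$ times the $i$th row of $U$, and let $x_j$ be $\sqrt n$ times the $j$th row of $V$. Then
\begin{equation}\label{eq:iso}
\sum_i x_ix_i^\T=\sum_j x_jx_j^\T=nI_r .
\end{equation}
The numbers $|x_v|^2/n$ are the leverage scores. We put $\ell=\max_v|x_v|^2$. For a square matrix, $\ell=\mu r$, where $\mu$ is the usual coherence. Our standing assumption is that, for a constant $K$,
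\begin{equation}\label{eq:A}
n_2\le Kn,\qquad \sum_v|x_v|^{60}\le Kn .
\end{equation}
By \eqref{eq:iso} and H\"older's inequality, this bounds $r$. The assumption holds whenever the aspect ratio, the rank and the coherence are bounded. It also allows $\ell$ to be as large as $n^{1/30}$.

\vspace{5pt}
{\bf Problem P1} (Threshold of a Given Matrix): Find $p_c$, as a function of $U$ and $V$, such that \eqref{eq:nnm} succeeds with high probability for $p\ge(1+\varepsilon)p_c$ and fails with high probability for $p\le(1-\varepsilon)p_c$.

\vspace{5pt}
{\bf Problem P2} (Explicit Constants): Evaluate $p_c$ for the standard families of matrices. The main case is the random orthogonal model \cite{CR}, in which $U$ and $V$ are independent and uniformly distributed.

\subsection{Literature Review and Main Contributions}

Cand\`es and Recht \cite{CR} proved the first exact recovery guarantees for \eqref{eq:nnm} under random sampling. The bounds were improved in \cite{CT,Gross,Recht,Chen}, and Ding and Chen \cite{DC} reached $O(\mu rn\log n\log(2\mu r))$ entries. Recently Hariri \cite{Hariri} and Yan et al.\ \cite{Yan} obtained $O(\mu rn\log n)$. This matches the worst case lower bound of Cand\`es and Tao \cite{CT}, and these two works are the closest to ours.

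All of these results have unspecified or non-sharp constants, and they need not give the right order for a particular matrix. In the random orthogonal model of fixed rank, $\mu r$ is of order $\log n$. The best of them then gives $O(n\log^2n)$ entries, while the coupon collector argument shows only that about $n\log n$ are necessary. Other decoders \cite{KMO} and sampling adapted to the leverage scores \cite{CBSW} have also been analyzed, again up to constants or logarithms.

For dense Gaussian measurements the transition is known precisely \cite{DGM,ALMT}. Donoho, Gavish and Montanari \cite{DGM} explicitly exclude entrywise sampling, and remark that its transition is observed at a different location. The absence of a corresponding theory for matrix completion is noted in \cite[Sec.~6.2]{BV}.

\vspace{5pt}
{\bf Contributions of the paper.} We solve Problem P1 for all matrices that satisfy \eqref{eq:A}. The threshold is that of a simple test applied to one row or column at a time (Theorem~\ref{thm:main}). It corresponds to order $n(\ell+\log n)$ entries, in place of the order $n\ell\log n$ given by the worst case theory.

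For Problem P2, we show that the threshold of the random orthogonal model is
\begin{equation}\label{eq:mstar}
m_*=\Big(n_1+n_2+\sqrt{n_2(n_1+n_2)}\Big)\log n
\end{equation}
for every fixed rank (Theorem~\ref{thm:haar}). We also evaluate the threshold for flat bases and for matrices with large leverage scores.

\subsection{Motivation}

Our starting point is the work of \"Oz\c celikkale, Y\"uksel and Ozaktas \cite{OYO} on Gaussian erasure channels. They show how the estimation error depends on the signal basis through the Gram matrix of the rows that survive the erasures. For their general high probability bound they separate compressible from incompressible vectors, following Rudelson and Vershynin \cite{RV}, and control the two classes by different mechanisms.

We apply this idea to the dual certificate of \eqref{eq:nnm}. With order $\log n$ observations in a row, some rows deviate from their mean by a constant factor, so a single concentration estimate loses the constant we seek. We therefore split the error of a candidate certificate into two parts. The spread part is removed by averaging over the whole graph. The compressible part lives on few vertices, and each of these removes its share by solving the least squares problem of its own erasure channel.

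Several other ingredients are borrowed. Dual certificates for \eqref{eq:nnm} are due to \cite{CR}, and building them by successive corrections is the golfing method of \cite{Gross}. Here all the corrections use the same observations. The separate treatment of atypical vertices, and the enlargement of a small set until the other vertices have few neighbors in it, come from work on sparse random graphs \cite{AK,FO}.

\subsection{Preliminaries and Notation}

We write $|\cdot|$ for the Euclidean norm or the size of a set, $\|\cdot\|$ for the operator norm, and $\circ$ for the entrywise product. We identify $\Omega$ with its $0$--$1$ matrix, and $J$ is the all-ones matrix. Probability at sampling rate $p$ is denoted by $P_p$. The abbreviation w.h.p.\ means with probability tending to one as $n\to\infty$. Positive constants $c,C$ may change from line to line and depend only on parameters that are held fixed.

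For an $n_1\times n_2$ matrix $Y$, we set $Y_{ji}=Y_{ij}$ and define
\[
(\cA Y)_v=\sum_w Y_{vw}x_w ,
\]
where $w$ runs over the side opposite to $v$. Thus $\cA Y=x$ means that $YV=U$ and $Y^\T U=V$. A family $z=(z_v)$ of vectors in $\R^r$ is \emph{balanced} if
\[
\sum_i x_iz_i^\T=\sum_j z_jx_j^\T .
\]
The family $x$ is balanced by \eqref{eq:iso}, and so is $\cA Y$ for every $Y$. We also put $\Pp Y=(I-UU^\T)Y(I-VV^\T)$.

We use four known facts.
\begin{itemize}
\item[(F1)] Let $Z$ be a sum of independent positive semidefinite $r\times r$ matrices of norm at most $s$, and let $\nu=\lmin(EZ)$. For $0<\eta<1$, we have $\lmin(Z)>(1-\eta)\nu$ with probability at least $1-re^{-\eta^2\nu/(2s)}$ \cite[Thm.~1.1]{Tropp}.
\item[(F2)] If $pn\ge L/2$ and $n_2\le Kn$, then w.h.p.\ $\|\Omega-pJ\|\le C\sqrt{pn}$ \cite[Thm.~5.2]{LR}. By Chernoff's bound, all degrees are then also at most $Cpn$ w.h.p.
\item[(F3)] If $f$ is decreasing and $g$ is increasing in $\Omega$, then $E[fg]\le E[f]E[g]$ \cite[Thm.~2.4]{Grimmett}.
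\item[(F4)] If $\cB$ is a decreasing event, $\beta\ge1$ and $1-p'=(1-p)^\beta$, then $P_{p'}(\cB)\le P_p(\cB)^\beta$. This is \cite[Thm.~2.38]{Grimmett} with present and absent edges exchanged.
\end{itemize}

Define the Gram matrices
\[
\Gamma_v=\sum_{w\in N(v)}x_wx_w^\T,\qquad
\Gamma_v^\tau=\sum_{w\in N(v),\,|x_w|\le\tau}x_wx_w^\T .
\]
By \eqref{eq:A}, the sum of $|x_w|^2$ over $|x_w|>\tau$ is at most $Kn\tau^{-58}$. Hence (F1) and \eqref{eq:iso} show that for every $\eta\in(0,1)$ there are constants $\tau,c$ such that, for all $v$ and $p$,
\begin{equation}\label{eq:gram}
P_p\big(\lmin(\Gamma_v^\tau)<(1-\eta)^2pn\big)\le re^{-cpn}.
\end{equation}

Section~\ref{sec:gen} treats Problem P1, with three lemmas proved in the appendices. Section~\ref{sec:special} treats Problem P2, and Section~\ref{sec:conc} concludes.

\section{The Threshold of a Given Matrix}\label{sec:gen}

\subsection{A Necessary Condition}

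We say that the vertex $v$ \emph{passes} if
\begin{equation}\label{eq:test}
\Gamma_v\succeq x_vx_v^\T .
\end{equation}
This test has an estimation theoretic meaning. Suppose that an unknown $a\in\R^r$ is encoded as $(\ip{a}{x_w})_w$, and that the coordinates in $N(v)$ are received in white noise of unit variance. Then \eqref{eq:test} says that $\ip{a}{x_v}$ has a linear unbiased estimate of variance at most one.

\begin{lemma}\label{lem:nec}
If $M$ is a minimizer of \eqref{eq:nnm}, then for every set $S$ of vertices on one side,
\begin{equation}\label{eq:hall}
\sum_{v\in S}x_vx_v^\T\preceq\sum_{w\in N(S)}x_wx_w^\T .
\end{equation}
In particular, every vertex passes.
\end{lemma}

\pf
By optimality, some subgradient $Y$ of the nuclear norm at $M$ is supported on $\Omega$. Every such subgradient satisfies $\|Y\|\le1$ and $\cA Y=x$ \cite{CR}. For $a\in\R^r$, the vector $(\ip{a}{x_v})_{v\in S}$ is therefore the image of $(\ip{a}{x_w})_{w\in N(S)}$ under a submatrix of $Y$ or $Y^\T$. Its norm cannot be larger.
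\myqed

\subsection{Sufficiency of the Single Vertex Test}

The probability that all vertices pass increases continuously and strictly from $0$ at $p=0$ to $1$ at $p=1$. Let $p_c=p_c(U,V)$ be the rate at which it equals $1/2$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:A} and fix $\varepsilon\in(0,1)$.
\begin{itemize}
\item[(a)] If $p\ge(1+\varepsilon)p_c$, then \eqref{eq:nnm} succeeds w.h.p.
\item[(b)] If $p\le(1-\varepsilon)p_c$, then w.h.p.\ $M$ is not a minimizer of \eqref{eq:nnm}.
\end{itemize}
The convergence is uniform over all $M$ satisfying \eqref{eq:A}, and
\begin{equation}\label{eq:order}
c(\ell+L)\le p_cn\le C(\ell+L).
\end{equation}
\end{theorem}

\begin{remark}
The singular values play no role. The tests of different rows are independent, as are those of different columns. Finding $p_c$ thus reduces to a tail estimate for one $r\times r$ random matrix at a time.
\end{remark}

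\pf
At $pn=C(\ell+L)$, \eqref{eq:gram} and a union bound give $\Gamma_v\succeq\ell I$ for all $v$ w.h.p. This proves the upper bound in \eqref{eq:order}. In particular $p_cn\le n^{1/4}$ for large $n$.

We will prove the following claim for every fixed $c_0>0$:
\begin{itemize}
\item[$(*)$] If $p\le p_c$ and all vertices pass with probability at least $c_0$ at rate $p$, then \eqref{eq:nnm} succeeds w.h.p.\ at rate $(1+\varepsilon)p$.
\end{itemize}
Taking $p=p_c$ gives (a). For (b), suppose that along a subsequence all vertices pass with probability at least $c_0$ at rate $(1-\varepsilon)p_c$. By $(*)$ and Lemma~\ref{lem:nec}, they all pass w.h.p.\ at rate $p_c$, which contradicts its definition. So w.h.p.\ some vertex fails, and Lemma~\ref{lem:nec} gives (b).

The first step toward $(*)$ is that a slightly higher rate gives every test a margin.

\begin{lemma}\label{lem:margin}
Under the hypothesis of $(*)$, we have $pn\ge L/2$ and $\ell\le2pn$ for large $n$. Let $\eta=\varepsilon/20$. There are a constant $\kappa>0$ and a rate $p'\in[p,(1+\varepsilon)p]$ at which, w.h.p.,
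\begin{equation}\label{eq:robust}
\sum_{w\in N(v)\setminus F}x_wx_w^\T\succeq(1+\eta)x_vx_v^\T
\end{equation}
for all $v$ and all $F$ with $|F|\le\kappa p'n$.
\end{lemma}

The proof is in Appendix~\ref{app:margin}. The first assertion, at $p=p_c$, gives the lower bound in \eqref{eq:order}. It suffices to prove success at rate $p'$. From now on we sample at that rate and write
\[
d=p'n\in[L/2,\,2n^{1/4}],\qquad b=d^{1/20}.
\]
We take $\tau$ from \eqref{eq:gram}. The second step sets aside the atypical vertices and satisfies their equations in advance.

\begin{lemma}\label{lem:stars}
W.h.p.\ there are a set $\cS$ of at most $n/d^2$ vertices and a matrix $Y_0$ supported on $\Omega$ with the following properties.
\begin{itemize}
\item[(i)] Every $v\notin\cS$ satisfies $|x_v|\le b$ and
\begin{equation}\label{eq:reg}
\sum_{w\in N(v)\setminus\cS,\ |x_w|\le\tau}x_wx_w^\T\succeq\frac d3I .
\end{equation}
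\item[(ii)] $\|Y_0\|\le(1+\eta)^{-1/2}$. Moreover $(\cA Y_0)_v=x_v$ for $v\in\cS$, and $|(\cA Y_0)_v|\le C$ for $v\notin\cS$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:stars}. The third step solves the remaining equations exactly at a negligible cost. It is deterministic, and it uses the splitting into spread and compressible parts.

\begin{lemma}\label{lem:solve}
Suppose that the conclusions of (F2) hold at rate $p'$, that $|\cS|\le n/d^2$, and that (i) holds. Let $n$ be large. If $z$ is balanced, vanishes on $\cS$, and satisfies $\max_v|z_v|\le R$, then some $Y_1$ supported on $\Omega$ satisfies
\[
\cA Y_1=z,\qquad\|\Pp Y_1\|\le Cd^{-1/10}R .
\]
\end{lemma}

The proof is in Appendix~\ref{app:solve}. We apply the lemma to $z=x-\cA Y_0$, for which we may take $R=Cb$. The matrix $Y=Y_0+Y_1$ is supported on $\Omega$ and satisfies $\cA Y=x$. Hence $Y=UV^\T+\Pp Y$, and for large $n$
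\[
\|\Pp Y\|\le(1+\eta)^{-1/2}+Cd^{-1/20}<1 .
\]
In particular $\|Y\|=1$. Every feasible $X$ now obeys
\[
\|X\|_*\ge\ip{Y}{X}=\ip{Y}{M}=\|M\|_* .
\]

Suppose that equality holds. Each singular pair $(s,t)$ of $X$ with a nonzero singular value then has $s^\T Yt=1$. Since $\|\Pp Y\|<1$, the vectors $s$ and $t$ lie in the ranges of $U$ and $V$. So $X-M=UBV^\T$ for an $r\times r$ matrix $B$, and $x_i^\T Bx_j=0$ on every edge. By \eqref{eq:reg}, $x_i^\T B=0$ for every row $i\notin\cS$. These $x_i$ span $\R^r$, by \eqref{eq:reg} applied to any column outside $\cS$. Thus $B=0$ and $X=M$. This proves $(*)$. All the estimates depend on $M$ only through $K$, which gives the uniformity.
\myqed

\subsubsection{Discussion}
Some restriction on the leverage scores is needed. Let $n_1=n_2$ and $r=1$, and let all entries of $V$ equal $n^{-1/2}$. Let $U$ carry $0.9$ of its squared norm evenly on a set $S$ of about $n/L^2$ rows, and the rest evenly on the other rows.

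At $pn=L^2$ all vertices pass w.h.p., since a row of $S$ needs only about $0.9L^2$ neighbors and every other vertex needs a bounded number. At $pn=2L^2$, however, $N(S)$ contains only a fraction $1-e^{-2}+o(1)<0.9$ of the columns. So \eqref{eq:hall} fails at twice the rate $p_c$. Condition \eqref{eq:A} rules out such collective obstructions.

\section{Special Cases}\label{sec:special}

We now evaluate $p_c$. By Theorem~\ref{thm:main}, each result below is the sharp threshold of \eqref{eq:nnm}. We use the following bound twice. If $W\succeq0$ is a random $r\times r$ matrix, $t\ge0$ and $\theta>0$, then
\begin{multline}\label{eq:net}
P\big(\lmin(W)\le t,\ \|W\|\le L^2\big)\\
\le(5L^2)^re^{\theta(t+1)}\sup_{|a|=1}E\,e^{-\theta a^\T Wa}.
\end{multline}
Indeed, the unit sphere has a $1/(2L^2)$-net with at most $(5L^2)^r$ points. On the event in question, some point $a$ of the net has $a^\T Wa\le t+1$, and Markov's inequality applies.

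\subsection{Flat Bases}

We call a sequence of pairs $(U,V)$ \emph{flat} if $\ell$ is bounded and the following holds. For every $\delta>0$ there is $t>0$ such that, for large $n$ and every unit vector $a$, at most a fraction $\delta$ of the vertices on each side have $|\ip{a}{x_v}|\le t$.

The first $2s+1$ real Fourier vectors, for fixed $s$, are an example. Here $\ip{a}{x_v}$ samples a trigonometric polynomial of degree at most $s$ on a regular grid. Such a polynomial is small only on boundedly many arcs of small total length, uniformly in $a$.

\begin{corollary}\label{cor:flat}
For flat bases with $n_2\le Kn$,
\[
p_cn_1n_2=(1+o(1))\,n_2\log n .
\]
\end{corollary}

\pf
Assumption \eqref{eq:A} holds, with a larger $K$, because $\ell$ is bounded. Let $pn=(1+\varepsilon)L$. Both sides have at least $n$ vertices, so
\[
E\,e^{-\theta a^\T\Gamma_va}\le\exp\big(-pn(1-\delta)(1-e^{-\theta t^2})\big).
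\]
For $\delta$ small and $\theta$ large, this is at most $n^{-1-\varepsilon/2}$. By (F2), $\max_v\|\Gamma_v\|\le L^2$ w.h.p. Now \eqref{eq:net} and a union bound give $\Gamma_v\succeq\ell I$ for all $v$ w.h.p.

Let $pn=(1-\varepsilon)L$. The columns are isolated independently, each with probability $n^{-1+\varepsilon+o(1)}$, and at least half of them have $x_j\ne0$. So w.h.p.\ one of them fails.
\myqed

\subsection{Large Leverage Scores}

\begin{corollary}\label{cor:spiky}
If \eqref{eq:A} holds and $\ell/L\to\infty$, then $p_c=(1+o(1))\,\ell/n$.
\end{corollary}

\pf
At $pn=(1+\varepsilon)\ell$, \eqref{eq:gram} with small $\eta$ gives $\Gamma_v\succeq\ell I$ for all $v$ w.h.p. At $pn=(1-\varepsilon)\ell$, take $v$ with $|x_v|^2=\ell$ and put $a=x_v/|x_v|$. The variable $a^\T\Gamma_va$ has mean $pn$ and variance at most $p\sum_w|x_w|^4\le Cpn$. By Chebyshev's inequality, $v$ fails w.h.p.
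\myqed

\subsection{The Random Orthogonal Model}

\begin{theorem}\label{thm:haar}
Fix $r$, $K$ and $\varepsilon\in(0,1)$, and let $n_2\le Kn$. Let $U$ and $V$ be independent and uniformly distributed, and let $m_*$ be given by \eqref{eq:mstar}. Then \eqref{eq:nnm} succeeds w.h.p.\ if $m\ge(1+\varepsilon)m_*$, and fails w.h.p.\ if $m\le(1-\varepsilon)m_*$. For square matrices, $m_*=(2+\sqrt2)\,n\log n$.
\end{theorem}

\pf
We may write $U=G(G^\T G)^{-1/2}$ and $V=H(H^\T H)^{-1/2}$, where $G$ and $H$ are independent standard Gaussian matrices. Denote their rows by $g_v$. The matrices $G^\T G/n_1$ and $H^\T H/n_2$ tend to $I_r$ in probability. By the law of large numbers, \eqref{eq:A} holds w.h.p.\ for a suitable constant.

\emph{Success.} We show that all vertices pass w.h.p.\ when $m=(1+\varepsilon)m_*$. Since $\varepsilon$ is arbitrary, Theorem~\ref{thm:main}(a), applied conditionally on $U$ and $V$, then gives the assertion.

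Let $v$ lie on a side with $n_s$ vertices, and let the other side have $n_o$ vertices. Put $W_v=\sum_{w\in N(v)}g_wg_w^\T$, which is independent of $g_v$. Fix a small $\eta>0$. W.h.p., every vertex $v$ that fails satisfies
\begin{equation}\label{eq:bad}
\lmin(W_v)\le(1+\eta)\frac{n_o}{n_s}|g_v|^2 .
\end{equation}
Also $E\exp(\operatorname{tr}W_v/4)\le n^C$, so w.h.p.\ $\|W_v\|\le L^2$ for all $v$. For a unit vector $a$,
\[
E\,e^{-\theta a^\T W_va}\le\exp\big(-pn_o(1-(1+2\theta)^{-1/2})\big).
\]
We apply \eqref{eq:net} conditionally on $g_v$, with $\theta=(\frac12-\eta)n_s/n_o$. Since $(\frac12-\eta)(1+\eta)<\frac12$, the resulting exponential of $|g_v|^2$ has bounded expectation. The probability that \eqref{eq:bad} holds and $\|W_v\|\le L^2$ is therefore at most $CL^{2r}e^{-f(\eta)}$, where
\[
f(\eta)=pn_o\Big(1-\big(1+(1-2\eta)n_s/n_o\big)^{-1/2}\Big).
\]
A direct calculation gives
\begin{equation}\label{eq:f0}
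f(0)=\frac{m}{n_1+n_2+\sqrt{n_o(n_1+n_2)}}\ge\frac{m}{m_*}L,
\end{equation}
with equality when $v$ is a row. For small $\eta$ we get $f(\eta)\ge(1+\varepsilon/2)L$, and a union bound finishes this part.

\emph{Failure.} We may take $m=(1-\varepsilon)m_*$. The first columns of $U$ and $V$ can be represented as $g/|g|$ and $h/|h|$, with independent standard Gaussian vectors $g$ and $h$. W.h.p.\ $|g|^2/|h|^2\le(1+\eta)n_1/n_2$. Testing \eqref{eq:test} against the first coordinate vector, we see that row $i$ then fails whenever
\begin{equation}\label{eq:rowfail}
g_i^2>(1+\eta)\frac{n_1}{n_2}\sum_{j\in N(i)}h_j^2 .
\end{equation}
Given $h$, these events are independent and have a common probability $q$. We have $P(g_i^2>t)\ge c_\eta e^{-(1+\eta)t/2}$ for all $t\ge0$. Put $\theta=(1+\eta)^2n_1/(2n_2)$. By the law of large numbers, w.h.p.\ over $h$,
\begin{align*}
q&\ge c_\eta\prod_j\big(1-p(1-e^{-\theta h_j^2})\big)\\
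&=\exp\big(-pn_2(1-(1+2\theta)^{-1/2})+o(L)\big).
\end{align*}
By the equality case of \eqref{eq:f0}, the exponent is $-(1-\varepsilon)L+O(\eta L)+o(L)$. For small $\eta$ we have $nq\to\infty$. So w.h.p.\ some row satisfies \eqref{eq:rowfail}, and Lemma~\ref{lem:nec} applies.
\myqed

\subsubsection{Discussion}
Two square matrices with the same singular values can have thresholds that differ by the factor $2+\sqrt2$, according to whether their bases are flat or uniformly random. In the random case, the bottleneck is a row that has large leverage and also has few and weak neighbors. For rectangular matrices it lies on the shorter side, whereas the coupon collector obstruction lies on the longer side.

The extra factor reflects the decoder. A rank one matrix with nonzero entries can be completed by elimination as soon as $\Omega$ is connected, which takes $(1+o(1))\,n\log n$ entries in the square case.

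\section{Conclusions}\label{sec:conc}

We have located the phase transition of nuclear norm matrix completion for all matrices of bounded rank that satisfy a moment condition on their leverage scores. To first order, a single row or column is the only obstruction to recovery. This gave explicit thresholds for random, flat and highly coherent singular bases.

Our results are asymptotic and concern the leading term. We have not determined the width of the transition or the weakest moment condition, and the exponent in \eqref{eq:A} has not been optimized. The argument does not cover ranks of order $\log n$ or larger.

\appendices

\section{Proof of Lemma~\ref{lem:margin}}\label{app:margin}

In this appendix $d=pn\le n^{1/4}$. Let $q_v$ be the probability that $v$ fails at rate $p$. Tests on one side are independent, so the product of $1-q_v$ over either side is at least $c_0$. Hence
\begin{equation}\label{eq:sumq}
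q_v\le1-c_0,\qquad\sum_vq_v\le2\log(1/c_0).
\end{equation}

By \eqref{eq:iso}, \eqref{eq:A} and the Cauchy--Schwarz inequality, at least $cn$ columns have $x_j\ne0$. Each of them fails when it is isolated, which has probability $e^{-(1+o(1))d}$. Thus \eqref{eq:sumq} gives $d\ge L/2$.

For $x_v\neq0$ and $a=x_v/|x_v|$, the variable $a^\T\Gamma_va$ has mean $d$ and variance at most $Cd$. It is at least $|x_v|^2$ with probability at least $c_0$. Chebyshev's inequality gives
\begin{equation}\label{eq:ell}
\ell\le d+C\sqrt d\le2d .
\end{equation}

Let $\beta=1+\varepsilon/3$ and $p_1=\beta p$, and define $p'$ by $1-p'=(1-p_1)^\beta$. Then $p\le p'\le\beta^2p\le(1+\varepsilon)p$. Let $\cB_v$ be the event that \eqref{eq:robust} fails for some $F$ with $|F|\le2\kappa d$. This event is decreasing. We bound its probability at rate $p_1$ in two ways.

First, $(1-\eta)^2\beta\ge1+\varepsilon/5$. So \eqref{eq:gram} gives $\Gamma_v^\tau\succeq(1+\varepsilon/5)dI$ except with probability $re^{-c_1d}$, where $c_1$ does not depend on $\kappa$. Removing $F$ subtracts at most $2\kappa\tau^2dI$. If $2\kappa\tau^2\le\varepsilon/10$, then \eqref{eq:ell} shows that for large $n$
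\begin{equation}\label{eq:b1}
P_{p_1}(\cB_v)\le re^{-c_1d}.
\end{equation}

Second, suppose that $\cB_v$ occurs at rate $p_1$. Choose $F\subset N(v)$ and $a$ with $|F|\le2\kappa d$ and
\[
\sum_{w\in N(v)\setminus F}\ip{a}{x_w}^2<(1+\eta)\ip{a}{x_v}^2 .
\]
Keep each edge independently with probability $1/\beta$, which produces a sample at rate $p$. All edges from $v$ to $F$ disappear with probability at least $(1-1/\beta)^{2\kappa d}$. Independently, by Markov's inequality, the surviving part of the sum is smaller than $\ip{a}{x_v}^2$ with probability at least $1-(1+\eta)/\beta>0$. If both events occur, then $v$ fails. Hence
\begin{equation}\label{eq:b2}
P_{p_1}(\cB_v)\le Ce^{c_2\kappa d}q_v,
\end{equation}
where $c_2=-2\log(1-1/\beta)$.

Combining (F4), \eqref{eq:b1} and \eqref{eq:b2}, we obtain
\[
P_{p'}(\cB_v)\le P_{p_1}(\cB_v)^{1+\varepsilon/3}\le Cq_v\,e^{(c_2\kappa-c_1\varepsilon/3)d}.
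\]
Choose $\kappa$ so that also $c_2\kappa\le c_1\varepsilon/6$. By \eqref{eq:sumq}, the sum over $v$ tends to zero. Since $\kappa p'n\le2\kappa d$, the lemma follows.
\myqed

\section{Proof of Lemma~\ref{lem:stars}}\label{app:stars}

Here $d=p'n$. Define
\[
\cS=\{v:\ |x_v|>b\ \text{ or }\ \lmin(\Gamma_v^\tau)<d/2\}.
\]
The event $v\in\cS$ is decreasing and depends only on the edges at $v$. Since $b^{60}=d^3$, \eqref{eq:A} and \eqref{eq:gram} give
\begin{equation}\label{eq:ES}
\sum_vP(v\in\cS)\le Cnd^{-3}.
\end{equation}
By Markov's inequality, $|\cS|\le n/d^2$ w.h.p.

\emph{The vertices of $\cS$ rarely interact.} For a vertex $v$, let
\[
Z_v=|N(v)\cap\cS|,\qquad Z_v'=\sum_{u\in\cS,\,u\ne v}|N(u)\cap N(v)| .
\]
The events $w\in N(v)\cap\cS$ are independent for different $w$. By (F3), each has probability at most $p'P(w\in\cS)$. So \eqref{eq:ES} gives $E\,d^{Z_v}\le\exp(dp'\cdot Cnd^{-3})\le C$.

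Next condition on $N(v)$, and assume that $|N(v)|\le Cd$. Only vertices $u$ on the side of $v$ contribute to $Z_v'$, and their contributions are independent. By (F3),
\begin{multline*}
E\big[1_{\{u\in\cS\}}\big(d^{|N(u)\cap N(v)|}-1\big)\big]\\
\le P(u\in\cS)\big((1+p'd)^{Cd}-1\big)\le Cp'd^2\,P(u\in\cS),
\end{multline*}
where we used $p'd^2=d^3/n\to0$. With \eqref{eq:ES}, the conditional expectation of $d^{Z_v'}$ is at most $C$.

Put $\kappa_0=\min\{\kappa/2,\,1/(6\tau^2)\}$. We have $nd^{-\kappa_0d/2}\to0$ because $d\ge L/2$. Markov's inequality, the degree bound in (F2) and a union bound show that w.h.p.
\begin{equation}\label{eq:few}
Z_v+Z_v'\le\kappa_0d\quad\text{for all }v .
\end{equation}
If $v\notin\cS$, discarding its neighbors in $\cS$ lowers $\lmin(\Gamma_v^\tau)$ by at most $\kappa_0\tau^2d\le d/6$. This proves (i).

\emph{Construction of $Y_0$.} Assume \eqref{eq:robust} and \eqref{eq:few}. For $v\in\cS$, let $N^*(v)$ consist of the neighbors of $v$ that lie outside $\cS$ and have no other neighbor in $\cS$. By \eqref{eq:few}, at most $\kappa d/2$ neighbors are omitted.

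Let $k=\lfloor\kappa d/2\rfloor$ and $\rho=(1+\eta)^{-1/2}$. We claim that some $y=(y_w)_{w\in N^*(v)}$ satisfies
\begin{equation}\label{eq:star}
\sum_wy_wx_w=x_v,\qquad|y|\le\rho,\qquad\max_w|y_w|\le k^{-1/2}.
\end{equation}
The two inequalities define a compact convex set. By separation, it suffices to find, for each $a\in\R^r$, a point $y$ of this set with $\ip{y}{t}\ge\ip{a}{x_v}$, where $t_w=\ip{a}{x_w}$.

By \eqref{eq:robust}, the vector $t$ still has norm at least $|\ip{a}{x_v}|/\rho$ after its $k$ largest coordinates in modulus are removed. If $t$ has at most $k$ nonzero coordinates, then $\ip{a}{x_v}=0$ and we take $y=0$. Otherwise, let $\tilde t$ be $t$ clipped at its $k$th largest modulus, and take $y=\rho\tilde t/|\tilde t|$. Then $|\tilde t|\ge\sqrt k\max_w|\tilde t_w|$, so $y$ belongs to the set. Moreover $\ip{y}{t}\ge\rho|\tilde t|\ge|\ip{a}{x_v}|$. This proves the claim.

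For each $v\in\cS$, place these coefficients on the edges from $v$ to $N^*(v)$, and let all other entries of $Y_0$ vanish. The resulting stars have disjoint vertex sets, so $\|Y_0\|\le\rho$. By \eqref{eq:star}, $(\cA Y_0)_v=x_v$ on $\cS$. A vertex $w\notin\cS$ belongs to at most one star, so $|(\cA Y_0)_w|\le\sqrt{\ell/k}\le C$. This proves (ii).
\myqed

\section{Proof of Lemma~\ref{lem:solve}}\label{app:solve}

We construct a matrix $Y$, supported on the edges that avoid $\cS$, such that
\begin{equation}\label{eq:round}
\max_v|z_v-(\cA Y)_v|\le R/2,\qquad\|\Pp Y\|\le Cd^{-1/10}R,
\end{equation}
and whose entries are at most $CR$ in modulus. The new residual $z-\cA Y$ is again balanced and vanishes on $\cS$. We can therefore repeat the construction with $R/2,R/4,\dots$ on the same graph. The sum of the resulting series is the required $Y_1$.

\subsection{The Spread Part}

Let $\Xi=n^{-1}\sum_ix_iz_i^\T$. By \eqref{eq:iso} and the Cauchy--Schwarz inequality, $\|\Xi\|\le R$. Put $a_i=z_i-\Xi^\T x_i$ for rows and $a_j=z_j$ for columns, so that $|a_v|\le R(1+|x_v|)$. Define
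\[
\Delta_{ij}=\big(\ip{a_i}{x_j}+\ip{x_i}{a_j}\big)/n .
\]
Then $\Pp\Delta=0$. Using \eqref{eq:iso} and the balance of $z$, we find
\begin{align*}
(\cA\Delta)_i&=a_i+\Xi^\T x_i=z_i,\\
(\cA\Delta)_j&=(\Xi-\Xi)x_j+a_j=z_j .
\end{align*}

Let $\Delta^\circ$ be $\Delta$ with the rows and columns in $\cS$ set to zero. We have $|\Delta_{ij}|\le2R(1+|x_i|)(1+|x_j|)/n$. By \eqref{eq:A} and the Cauchy--Schwarz inequality,
\[
\sum_v(1+|x_v|)^2\le Cn,\qquad\sum_{v\in\cS}(1+|x_v|)^2\le Cn/d .
\]
Hence the Frobenius norm of $\Delta-\Delta^\circ$ is at most $CR/\sqrt d$.

Set $Y'=\Omega\circ\Delta^\circ/p'$. For matrices $A,B$ with rows $A_i,B_j$, we have the standard inequality
\[
\|W\circ(AB^\T)\|\le\|W\|\max_i|A_i|\max_j|B_j| .
\]
It follows by expanding $AB^\T$ over the columns and applying the Cauchy--Schwarz inequality. We use it with $W=\Omega-p'J$. Outside $\cS$ we have $|x_v|\le b$ and $|a_v|\le2bR$, so (F2) gives $\|Y'-\Delta^\circ\|\le Cb^2R/\sqrt d$. Therefore
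\begin{equation}\label{eq:bulk}
\|\Pp Y'\|\le\|Y'-\Delta\|\le Cb^2R/\sqrt d .
\end{equation}

The residual $z'=z-\cA Y'=\cA(\Delta-Y')$ vanishes on $\cS$, and
\begin{equation}\label{eq:l2}
\sum_v|z_v'|^2\le2nr\|\Delta-Y'\|^2\le Cnb^4R^2/d .
\end{equation}
The entries of $Y'$ are at most $Cb^2R/d$ in modulus, and the degrees are at most $Cd$. Hence also
\begin{equation}\label{eq:linf}
\max_v|z_v'|\le Cb^3R .
\end{equation}

\subsection{The Compressible Part}

Let $Q_0=\{v:|z_v'|>R/4\}$. By \eqref{eq:l2}, $|Q_0|\le Cnd^{-4/5}\le n/(2\sqrt d)$. If $Q_0$ is empty, then $Y=Y'$ satisfies \eqref{eq:round}, so we assume that it is not.

By (F2), any set $Q$ of at most $n/\sqrt d$ vertices spans at most
\begin{equation}\label{eq:sparse}
p'|Q|^2+C\sqrt d\,|Q|\le C_1\sqrt d\,|Q|
\end{equation}
edges. Put $D=3C_1\sqrt d$. Starting from $Q_0$, repeatedly add a vertex outside $\cS$ that has more than $D$ neighbors in the current set. After $|Q_0|$ additions, the set would have $2|Q_0|$ vertices and more than $D|Q_0|$ edges, contrary to \eqref{eq:sparse}. So the process stops at a set $Q$ with $|Q|\le n/\sqrt d$. Every vertex outside $Q\cup\cS$ has at most $D$ neighbors in $Q$.

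By \eqref{eq:sparse}, every nonempty subset of $Q$ contains a vertex with at most $D$ neighbors in that subset. Removing such vertices one at a time orders $Q$ so that each vertex has at most $D$ later neighbors in $Q$.

For $v\in Q$, let $N'(v)$ consist of the neighbors $w\notin\cS$ with $|x_w|\le\tau$ that are not later vertices of $Q$. Two properties follow. First, \eqref{eq:reg} gives
\[
\Gamma_v':=\sum_{w\in N'(v)}x_wx_w^\T\succeq\Big(\frac d3-D\tau^2\Big)I\succeq\frac d4I .
\]
Second, each $w$ belongs to $N'(v)$ for at most $D$ vertices $v$. For $w\notin Q$ this is the stopping rule. For $w\in Q$, every such $v$ is a later neighbor of $w$.

Each $v\in Q$ now solves its own equation by least squares. Put
\[
B_{vw}=\ip{(\Gamma_v')^{-1}z_v'}{x_w},\qquad v\in Q,\ w\in N'(v),
\]
and $B_{vw}=0$ for all other ordered pairs. Then $\sum_wB_{vw}x_w=z_v'$ for $v\in Q$. By \eqref{eq:linf},
\[
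|B_{vw}|\le Cb^3R/d,\qquad\sum_wB_{vw}^2\le Cb^6R^2/d .
\]
Each column of $B$ has at most $D$ nonzero entries. Applying the Cauchy--Schwarz inequality row by row gives $\|B\|^2\le CDb^6R^2/d$. Thus the matrix $Y''_{ij}=B_{ij}+B_{ji}$ satisfies
\begin{equation}\label{eq:local}
\|Y''\|\le2\|B\|\le Cb^3d^{-1/4}R=Cd^{-1/10}R .
\end{equation}

Finally,
\[
z_w'-(\cA Y'')_w=1_{\{w\notin Q\}}z_w'-\sum_vB_{vw}x_v .
\]
The first term has norm at most $R/4$. The second has norm at most $CDb^4R/d\le Cd^{-3/10}R\le R/4$ for large $n$. Together with \eqref{eq:bulk} and \eqref{eq:local}, this shows that $Y=Y'+Y''$ satisfies \eqref{eq:round}.
\myqed

\begin{thebibliography}{99}

\bibitem{CR} E.~J. Cand\`es and B.~Recht, ``Exact matrix completion via convex optimization,'' \emph{Found. Comput. Math.}, vol.~9, 2009.

\bibitem{CT} E.~J. Cand\`es and T.~Tao, ``The power of convex relaxation: Near-optimal matrix completion,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010.

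\bibitem{Gross} D.~Gross, ``Recovering low-rank matrices from few coefficients in any basis,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.

\bibitem{Recht} B.~Recht, ``A simpler approach to matrix completion,'' \emph{J. Mach. Learn. Res.}, vol.~12, 2011.

\bibitem{Chen} Y.~Chen, ``Incoherence-optimal matrix completion,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.

\bibitem{DC} L.~Ding and Y.~Chen, ``Leave-one-out approach for matrix completion: Primal and dual analysis,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, 2020.

\bibitem{Hariri} E.~Hariri, ``Optimal matrix completion,'' arXiv:2611.40571, 2026.

\bibitem{Yan} H.~Yan, Y.~Cao, Y.~Tong, Q.~Zhang, C.~Lu, X.~Hu, and B.~Zhou, ``Achieving order-optimal matrix completion via nuclear norm minimization,'' arXiv:2612.05894, 2026.

\bibitem{KMO} R.~H. Keshavan, A.~Montanari, and S.~Oh, ``Matrix completion from a few entries,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, 2010.

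\bibitem{CBSW} Y.~Chen, S.~Bhojanapalli, S.~Sanghavi, and R.~Ward, ``Completing any low-rank matrix, provably,'' \emph{J. Mach. Learn. Res.}, vol.~16, 2015.

\bibitem{DGM} D.~L. Donoho, M.~Gavish, and A.~Montanari, ``The phase transition of matrix recovery from Gaussian measurements matches the minimax MSE of matrix denoising,'' \emph{Proc. Natl. Acad. Sci. USA}, vol.~110, 2013.

\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~B. McCoy, and J.~A. Tropp, ``Living on the edge: Phase transitions in convex programs with random data,'' \emph{Inf. Inference}, vol.~3, 2014.

\bibitem{BV} S.~P. Burnwal and M.~Vidyasagar, ``Deterministic completion of rectangular matrices using asymmetric Ramanujan graphs: Exact and stable recovery,'' arXiv:1908.00963, 2019.

\bibitem{OYO} A.~\"Oz\c celikkale, S.~Y\"uksel, and H.~M. Ozaktas, ``Unitary precoding and basis dependency of MMSE performance for Gaussian erasure channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, 2014.

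\bibitem{RV} M.~Rudelson and R.~Vershynin, ``The Littlewood--Offord problem and invertibility of random matrices,'' \emph{Adv. Math.}, vol.~218, 2008.

\bibitem{AK} N.~Alon and N.~Kahale, ``A spectral technique for coloring random 3-colorable graphs,'' \emph{SIAM J. Comput.}, vol.~26, 1997.

\bibitem{FO} U.~Feige and E.~Ofek, ``Spectral techniques applied to sparse random graphs,'' \emph{Random Structures Algorithms}, vol.~27, 2005.

\bibitem{Tropp} J.~A. Tropp, ``User-friendly tail bounds for sums of random matrices,'' \emph{Found. Comput. Math.}, vol.~12, 2012.

\bibitem{LR} J.~Lei and A.~Rinaldo, ``Consistency of spectral clustering in stochastic block models,'' \emph{Ann. Statist.}, vol.~43, 2015.

\bibitem{Grimmett} G.~Grimmett, \emph{Percolation}, 2nd ed. Springer, 1999.

\end{thebibliography}

\end{document}
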